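# Nonlinear radial stability of the Sedov–Taylor blast wave

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Sedov–Taylor–von Neumann point explosion is nonlinearly asymptotically stable under spherically symmetric perturbations of the full three-dimensional Euler equations. The result covers every $1<\gamma<7$, which is the whole range in which the blast wave has positive central pressure. The perturbed flows are smooth behind the shock and have positive density at the centre. If the ambient gas is cold, they exist for all time and converge to the blast wave at a power rate. If it has a small pressure $p_\infty$, they follow the blast wave for a time of order $p_\infty^{-5/6}$. The proof is not computer-assisted.

## 1. Introduction

### 1.1 The problem

We study radial solutions of the Euler equations in $\mathbb R^3$,
$$
\rho_t+r^{-2}(r^2\rho u)_r=0,\qquad \rho(u_t+uu_r)+p_r=0,\qquad (\partial_t+u\partial_r)(p\rho^{-\gamma})=0, \tag{1.1}
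$$
in a ball $r\le R(t)$. The boundary is a shock running into gas at rest, with density $1$ and pressure $p_\infty\ge0$. The Rankine–Hugoniot conditions for the inner traces are
$$
\dot R^2=\tfrac12\big((\gamma+1)p+(\gamma-1)p_\infty\big),\qquad u=\frac{p-p_\infty}{\dot R},\qquad \rho=\frac{\dot R}{\dot R-u}. \tag{1.2}
$$
The energy $E=\int_0^R\big(\frac12\rho u^2+\frac{p-p_\infty}{\gamma-1}\big)r^2dr$ is conserved.

For $p_\infty=0$, Sedov, von Neumann and Taylor [1–3] found the self-similar solution that describes a point explosion. We denote it by $(\bar\rho,\bar u,\bar p)$, normalize it by $\bar R=t^{2/5}$, and call its energy $\bar E$. For $1<\gamma<7$ its pressure is positive at the centre, while $\bar\rho\sim r^{3/(\gamma-1)}$ there. Its use in physics rests on the expectation that explosions of finite size converge to it. We prove this for nearby radial data.

### 1.2 Previous results

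To my knowledge, all earlier stability analyses of this solution are linear or numerical.

* Bernstein and Book [4] solved the linearized problem for the exceptional power-law profile $\gamma=7$.
* Ryu and Vishniac [5], Kushnir, Waxman and Shvarts [6], and Sanz et al. [7] computed modes numerically. Non-radial modes grow when $\gamma\lesssim1.2$, so a theorem for all $1<\gamma<7$ can be expected only in radial symmetry. Coughlin, Ro and Quataert [8] studied radial modes numerically.
* Ambient pressure was treated by linearization, for instance by Korobeinikov and Mel'nikova [9].

It is stressed in [6] that a physical flow has finite entropy at the centre. Such a flow is never a small *relative* perturbation of the blast wave.

The closest nonlinear theorems concern other flows. Cialdea [10] proved radial stability of Guderley's converging shock for $1<\gamma\le5/3$, with computer assistance. Zhou, Yu and Zhang [11] proved global stability of a piston-driven spherical shock for isentropic flow with $1<\gamma<3/2$ and small ambient density. In neither problem does the shocked gas contain the centre. Chen, Cialdea, Shkoller and Vicol [12] constructed new self-similar explosions, but did not prove their stability.

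### 1.3 The result

Fix $1<\gamma<7$ and put
$$
\sigma=\frac{\gamma-1}{\gamma}\in\Big(0,\frac67\Big),\qquad h=\frac56,\qquad \nu=\frac{2\sigma}5,\qquad e^\tau=t^{6/5}.
$$

A *smooth shock solution* is a solution of (1.1)–(1.2) such that $(\rho,u\,\mathbf x/r,p)$ is $C^\infty$ on $|\mathbf x|\le R(t)$, with $\rho,p>0$ there and $p>p_\infty$ at the shock. Data at $t=1$ are *admissible* if they have these regularity and positivity properties and satisfy the compatibility conditions of all orders at the shock.

We compare two flows using the particle label $a$ defined by
$$
\frac{a^3}3=\int_0^r p^{1/\gamma}\,r'^2\,dr',\qquad 0\le a\le Y(t).
$$
It is constant along particle paths, because $p^{1/\gamma}$ satisfies the continuity equation. The function $\omega=\rho p^{-1/\gamma}$ depends only on $a$. Put $w=(r/a)^2u$ and
$$
q_j=\partial_t^j(p-\bar p),\qquad v_j=\partial_t^j(w-\bar w).
$$
Differences and time derivatives are taken at fixed $a$, and the blast wave is continued analytically slightly past its shock $a=\bar Y(t)$. Let $\|\cdot\|$ be the norm of $L^2((0,Y),a^2da)$. At $t=1$ define $\mathcal N=\mathcal H+\mathcal L+\mathcal S$, where
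$$
\begin{aligned}
\mathcal H&=\|q_3\|+\|\sqrt\omega\,v_3\|,\\
\mathcal L&=|Y-\bar Y|+\|q_0\|_\infty+\|q_1\|_\infty+\|a^{2/3}q_2\|_\infty+\|a^{2/3}v_2\|_\infty,\\
\mathcal S&=\|\omega-\bar\omega\|_\infty+\|a(\omega-\bar\omega)'\|_\infty .
\end{aligned}
$$

The scaling
$$
(\rho,u,p)\mapsto(\rho,\ell^{3/5}u,\ell^{6/5}p)(\ell^{2/5}r,\ell t),\qquad p_\infty\mapsto \ell^{6/5}p_\infty, \tag{1.3}
$$
preserves the equations, the energy and the blast wave. We define $\mathcal N(\tau),\mathcal H(\tau),\dots$ by applying (1.3) with $\ell=t$ and evaluating at time $1$. Thus each term is multiplied by a fixed power of $t$. The rescaled ambient pressure is $\Pi(\tau)=p_\infty e^\tau$.

We also assume
$$
a\,\omega'(a)\ge-\tfrac12\,\omega(a). \tag{1.4}
$$
This holds whenever the specific entropy is nonincreasing in $r$, as it is in the blast wave.

**Theorem 1.** *For each $1<\gamma<7$ there are $\varepsilon,\lambda,C>0$ with the following property. Take admissible data at $t=1$ that satisfy (1.4), with $E=\bar E$, $\mathcal N(0)\le\varepsilon$ and $0\le p_\infty\le\varepsilon$. Then a unique smooth shock solution exists for as long as $p_\infty t^{6/5}\le\varepsilon$, and*
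$$
\mathcal N(\tau)\le C\big(\mathcal N(0)\,t^{-\lambda}+p_\infty t^{6/5}\big). \tag{1.5}
$$
*The same bound holds for*
$$
\Big|\frac{R(t)}{t^{2/5}}-1\Big|+\sup_{0\le\varrho\le1}\Big|(\rho,\,t^{3/5}u,\,t^{6/5}p)(\varrho R(t),t)-(\bar\rho,\bar u,\bar p)(\varrho,1)\Big|. \tag{1.6}
$$
*In particular, if $p_\infty=0$, the solution is global, forms no further singularity, and converges to the blast wave.*

The constants do not depend on the minimum of the initial density. The condition $E=\bar E$ only selects the blast wave with the right energy, and is achieved by a change of the unit of time.

**Proposition 2.** *There are admissible data with $E=\bar E$, $\omega'\ge0$ and arbitrarily small $\mathcal N(0)+p_\infty$, both for $p_\infty=0$ and for $p_\infty>0$.*

Section 6 also treats perturbations that keep the vacuum at the centre.

### 1.4 Method

We follow [10] in reducing stability to explicit inequalities along the profile. There, as in §3 below, the differentiated shock conditions become a feedback relation between differentiated Riemann variables, and the weights are adapted to the characteristics.

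In [10], a sonic point separates the shock from the far field. Here there is no sonic point: every sound wave returns to the shock after passing through a degenerate centre. There is also a neutral mode, the change of energy. We therefore use two estimates, in $L^2$ form.

* For third derivatives (§3), the first damps high frequencies. The weights combine conservation of wave action [13] with a Morawetz-type multiplier at the centre. The resulting damping estimate is of the kind used in [14].
* For integrated variables (§4), in the spirit of [15], the second gives a Liouville theorem for the linearized flow. The profile inequality reduces to the AM–GM inequality.

A compactness argument, of the type familiar from blow-up theory [16], joins the two (§5).

Constants depend only on $\gamma$ unless stated otherwise.

## 2. Preliminaries

### 2.1 Local theory

We use the following classical fact.

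**(LT)** *Admissible data generate a unique smooth shock solution on a maximal interval $[1,t_*)$. If $t_*<\infty$, then one of the following is unbounded: the $C^1$ norm of $(\rho,u\,\mathbf x/r,p)$ in the ball, $\|1/\rho\|_\infty$, $\|1/p\|_\infty$, or the shock value of $1/(p-p_\infty)$.*

Away from $r=0$, this is the theory of one-dimensional free boundary problems [17]. The ambient gas is undisturbed, the shock is noncharacteristic, and (1.2) determines $\dot R$ and the two incoming waves. Near $r=0$, it is the existence and continuation theory for symmetric hyperbolic systems [18, Theorems 2.1 and 2.2], applied on backward cones. The two are joined by finite speed of propagation.

### 2.2 The profile

Let $m=\int_0^r\rho r'^2dr'$, $e=p/((\gamma-1)\rho)$ and $\mathcal E=\int_0^m(\frac12u^2+e)\,dm'$. In the coordinates $(m,t)$, every solution satisfies
$$
r_t=u,\quad r^2r_m=\rho^{-1},\quad \mathcal E_t=-r^2up,\quad \mathcal E_m=\tfrac12u^2+e,\quad p=K(m)\rho^\gamma . \tag{2.1}
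$$

Now consider the blast wave, and omit bars. Put $s=\tau-\log 3m$, so that the shock is $s=0$ and the centre is $s=\infty$. In the coordinates $(\tau,s)$,
$$
D:=ht\,\partial_t|_m=\partial_\tau+\partial_s,\qquad m\partial_m=-\partial_s .
$$
By self-similarity, $r/R$, $\rho$, $\mathcal E$ and the quantities
$$
V=3D\log r,\quad n=1-V,\quad F=me,\quad z=\frac{u^2}{2e},\quad \chi=\frac z{1+z},\quad \zeta=\frac{z_s}z
$$
depend only on $s$. Hence (2.1) gives Sedov's integrals
$$
3m=n\rho r^3,\qquad ht\,r^2up=\frac F{1-\chi}, \tag{2.2}
$$
and from them
$$
V=\frac{1-\sigma}{1-\sigma\chi},\qquad n=\frac{\sigma(1-\chi)}{1-\sigma\chi}\le\sigma .
$$
Thus $V_s/V=\chi n\zeta$ and $n_s/n=-\chi V\zeta$. It follows that
$$
\frac{F_s}F=(\gamma-1)D\log\rho=-\sigma\,\frac{1-\chi\zeta}{1-\sigma\chi},\qquad D\log u=\frac V3-h+\chi n\zeta. \tag{2.3}
$$
Inserting these into $\zeta=2D\log u-F_s/F$ gives
$$
(1-\mu^2)\zeta=-\Lambda,\qquad \mu^2:=2\sigma\chi(1-\chi),\qquad \Lambda:=1-\frac\sigma3-\frac{5\sigma\chi}3 . \tag{2.4}
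$$

Since $\chi_s=\chi(1-\chi)\zeta$, this is an autonomous equation for $\chi$. At the shock, $\chi=\frac12$ and $\Lambda=1-\frac76\sigma$, which is positive exactly when $\gamma<7$. So $\chi$ decreases exponentially to $0$. We record four consequences.

1. We have $F_s\le-\sigma F$, and $\mathcal E+pr^3\le CF$.
2. Since $D\log p=F_s/(\sigma F)=-1+O(\chi)$, the pressure has a positive limit at the centre. All the ratios $t^j\partial_t^jp/p$ and $t^j\partial_t^jr/r$ are smooth functions of $\chi$, hence bounded.
3. Since $K\propto1/m$, we have $a^3\propto m^\sigma$, $\bar\omega\propto m^{1/\gamma}\propto a^{3/(\gamma-1)}$ and $\bar Y\propto t^\nu$. Functions of $s$ are functions of $y=at^{-\nu}$.
4. The curves $s=\text{const}$ move through the gas with speed $nu/V$. This is $\mu$ times the sound speed.

### 2.3 The equations in the label $a$

Put
$$
J=p^{-1/\gamma},\quad X=(r/a)^3,\quad \alpha=\frac J{\gamma p},\quad \beta=\omega X^{-4/3},\quad c=(\alpha\beta)^{-1/2}.
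$$
Write $\operatorname{div}w=w_a+2w/a$ and $\mathcal Af(a)=3a^{-3}\int_0^af\,a'^2da'$. Then (1.1) becomes
$$
\begin{gathered}
X=\mathcal AJ,\qquad w=\frac a3X_t,\qquad \operatorname{div}w=J_t=-\alpha p_t,\\
p_a=-\omega G,\qquad G=\frac a3X^{-4/3}\Big(X_{tt}-\frac{2X_t^2}{3X}\Big).
\end{gathered} \tag{2.5}
$$
The sound speed in this label is $c$. By item 4 above, $\bar c=\nu a/(t\mu)$. Conservation of mass at the shock gives $\dot Y=X^{2/3}\dot R/\omega$.

The advantage of this label is that the entropy enters only through the time-independent factor $\omega$. We never divide by $\omega$ near the centre.

Define
$$
P=q_3+\int_0^a(\omega-\bar\omega)\,\partial_t^3\bar G\,da',\qquad U=v_3 .
$$

**Lemma 3.** *At $t=1$, if $\mathcal N$ is small, then*
$$
|X-\bar X|+|X_t-\bar X_t|+|v_0|+|v_1|\le C\mathcal L, \tag{2.6}
$$
$$
|\partial_aq_0|+a^{1/2}\big(|\partial_aq_1|+|q_2|+|v_2|\big)+\|\partial_aq_2\|+\|\operatorname{div}v_2\|\le C\mathcal N. \tag{2.7}
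$$
*Moreover, with $\|\mathsf e_j\|\le C(\mathcal L+\mathcal S)$,*
$$
\alpha P_t+4\alpha_tP+\operatorname{div}U=\mathsf e_1,\quad
\beta U_t+4\beta_tU+P_a=\beta\mathsf e_2,\quad
\alpha P+\operatorname{div}v_2=\mathsf e_3. \tag{2.8}
$$

*Proof.* Let $J_j=\partial_t^j(J-\bar J)$. The chain rule gives $|J_0|+|J_1|+a^{2/3}|J_2|\le C\mathcal L$ and
$$
J_3=-\alpha q_3+O(\mathcal La^{-2/3}),\qquad J_4=-\alpha q_4-4\alpha_tq_3+O(\mathcal La^{-4/3}).
$$
Note that $\|a^{-4/3}\|<\infty$. We have $\partial_t^j(X-\bar X)=\mathcal AJ_j$, $v_j=\frac a3\mathcal AJ_{j+1}$ and $\operatorname{div}v_j=J_{j+1}$. This proves (2.6), the bound on $\operatorname{div}v_2$, and the first and third equations of (2.8). By Cauchy–Schwarz, $|v_2|\le Ca^{-1/2}\|J_3\|\le C\mathcal Na^{-1/2}$.

Differentiating $G$ gives
$$
\begin{aligned}
\partial_t^j(G-\bar G)&=X^{-4/3}v_{j+1}+O(\mathcal L)\qquad(j=0,1),\\
\partial_t^2(G-\bar G)&=X^{-4/3}v_3+O(\mathcal La^{-2/3}),\\
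\partial_t^3(G-\bar G)&=X^{-4/3}\Big(v_4-\frac{16X_t}{3X}v_3\Big)+O(\mathcal La^{-4/3}).
\end{aligned}
$$
Insert these into
$$
\partial_aq_j=-\omega\,\partial_t^j(G-\bar G)-(\omega-\bar\omega)\partial_t^j\bar G.
$$
For $j\le2$ we get the bounds on $\partial_aq_j$. For $j=3$ we get the second equation of (2.8), because $\beta_t/\beta=-4X_t/(3X)$. Finally, $|q_2(a)|\le|q_2(Y)|+a^{-1/2}\|\partial_aq_2\|$. ∎

In particular,
$$
|r/\bar r-1|+|u/\bar u-1|+|p/\bar p-1|+|\rho-\bar\rho|\le C\mathcal N. \tag{2.9}
$$
Since $r\partial_r$ of each Sedov profile is bounded, the quantity (1.6) is at most $C\mathcal N$.

Define a weaker size $\mathcal L_0$ by
$$
\mathcal L_0^2=|Y-\bar Y|^2+\|q_0\|^2+\|q_1\|^2+\|q_2\|^2+\|\sqrt\omega\,v_2\|^2 .
$$
For every $\epsilon>0$, if $\mathcal N$ is small enough depending on $\epsilon$, then
$$
\mathcal L\le\epsilon\,\mathcal N+C_\epsilon\mathcal L_0. \tag{2.10}
$$
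Indeed, by (2.7), $q_0$ and $q_1$ are $O(\mathcal N)$ in $C^{1/2}$. On $a\le a_0$ we have $a^{2/3}(|q_2|+|v_2|)\le Ca_0^{1/6}\mathcal N$. On $a\ge a_0$, the functions $q_2,v_2$ are $O_{a_0}(\mathcal N)$ in $H^1$, and $\omega\ge\bar\omega(a_0)/2$. Choose $a_0$ small and interpolate.

## 3. Damping of high frequencies

**Proposition 4.** *There are $\delta_0,c_0,C>0$ with the following property. Suppose that a smooth shock solution satisfies (1.4) at time $\tau_0$, and that $\mathcal N+\Pi\le\delta_0$ on $[\tau_0,\tau]$. Then (1.4) persists, and*
$$
\mathcal N(\tau)\le Ce^{-c_0(\tau-\tau_0)}\mathcal N(\tau_0)+C\sup_{[\tau_0,\tau]}\mathcal L_0+C\Pi(\tau), \tag{3.1}
$$
$$
\mathcal N(\tau)\le Ce^{C(\tau-\tau_0)}\big(\mathcal N(\tau_0)+\Pi(\tau_0)\big). \tag{3.2}
$$

*Proof.* By scaling, it suffices to verify each instantaneous estimate at $t=1$. Put $\mathcal R=\mathcal L+\mathcal S+\Pi$.

**Step 1: the differentiated shock conditions.** Let $\mathbf j_k$ be the list of the shock values of $Y$, $X$, and $\partial_t^jp,\partial_t^jw$ for $j\le k$. By (2.6), $\mathbf j_2$ differs from its Sedov value by $O(\mathcal L)$.

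By (1.2), $\omega(Y)$ and $\dot Y$ are smooth functions of $(\mathbf j_0,p_\infty)$. We use (2.5) and $aX_a=3(J-X)$ to eliminate $a$-derivatives. Then, along the shock, $\frac d{dt}\mathbf j_k$ is a smooth function of $(\mathbf j_{k+1},p_\infty)$, and
$$
\frac d{dt}\,\partial_t^k\binom pw=\mathsf T\,\partial_t^{k+1}\binom pw+\text{a smooth function of }(\mathbf j_k,p_\infty),\qquad
\mathsf T=\begin{pmatrix}1&-\dot Y\beta\\-\dot Y\alpha&1\end{pmatrix}.
$$

In particular, $\omega'(Y)$ is a smooth function of $(\mathbf j_1,p_\infty)$. Therefore
$$
|\dot Y-\dot{\bar Y}|+|(\omega-\bar\omega)(Y)|+|(\omega-\bar\omega)'(Y)|\le C(\mathcal L+\Pi). \tag{3.3}
$$
So $\omega'>0$ on newly shocked particles, and (1.4) persists. The function $\omega$ is frozen, and the scaling factor in $\mathcal S$ is $e^{-\tau/\gamma}$. Hence
$$
\mathcal S(\tau)\le e^{-(\tau-\tau_0)/\gamma}\mathcal S(\tau_0)+C\sup_{\tau_0\le\tau'\le\tau}e^{-(\tau-\tau')/\gamma}(\mathcal L+\Pi)(\tau'). \tag{3.4}
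$$

By (1.2) we also have $w=X^{2/3}\mathsf u(p,p_\infty)$ on the shock, where $\mathsf u(p,0)\propto\sqrt p$. Differentiate this three times along the shock and subtract the same identity for the blast wave. With the row vector $\mathsf l=(-X^{2/3}\mathsf u_p,\,1)$, we get
$$
\mathsf l\,\mathsf T^3\binom PU=O(\mathcal R)\qquad\text{at }a=Y. \tag{3.5}
$$

Introduce the Riemann variables $Z_\pm=\sqrt\alpha P\pm\sqrt\beta U$. The matrix $\mathsf T$ multiplies $Z_\pm$ by $1\mp\dot Y/c$. At the Sedov shock, $\dot Y/c=\mu=\sqrt{\sigma/2}$ and
$$
\sqrt{\beta/\alpha}\,X^{2/3}\mathsf u_p=\sqrt{\gamma p\rho}\;\frac u{2p}=\frac1{2\mu}.
$$
With Sedov coefficients, the kernel of $\mathsf l\,\mathsf T^3$ is therefore the line
$$
(2\mu+1)(1+\mu)^3Z_-=(2\mu-1)(1-\mu)^3Z_+ . \tag{3.6}
$$

**Step 2: a multiplier identity.** Let
$$
\mathcal Q=\int_0^Y\big[\varphi(\alpha P^2+\beta U^2)+2\psi\,\alpha\beta PU+\vartheta\,\beta Uv_2\big]a^2da.
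$$
Here $\varphi$, $\psi$, $\vartheta$ are smooth functions of $y$ multiplied by $t^6$, $t^{5+\nu}$, $t^5$ respectively. These powers make $\mathcal Q$ scale invariant.

Up to the errors $\mathsf e_j$, (2.8) gives
$$
\begin{aligned}
\partial_t(\alpha P^2+\beta U^2)&=-2\operatorname{div}(PU)-7(\alpha_tP^2+\beta_tU^2),\\
\partial_t(\alpha\beta PU)&=-\beta U\operatorname{div}U-\alpha PP_a-3(\alpha\beta)_tPU,\\
\partial_t(\beta Uv_2)&=\beta U^2-\alpha P^2-\operatorname{div}(Pv_2)-3\beta_tUv_2 .
\end{aligned}
$$
Integrate by parts. There is no contribution from $a=0$, and we obtain
$$
\begin{aligned}
\dot{\mathcal Q}={}&\int_0^Y\big[k_1\alpha P^2+k_2\beta U^2+2k_3\sqrt{\alpha\beta}\,PU\big]a^2da-Y^2\mathcal B\\
&+O\Big(\mathcal R\big(\mathcal R+\|P\|+\|\sqrt\beta U\|+|P(Y)|+|U(Y)|\big)\Big),
\end{aligned} \tag{3.7}
$$
where
$$
\begin{aligned}
k_1&=\varphi_t-7\varphi\frac{\alpha_t}\alpha+\psi_a+\frac{2\psi}a+\psi\frac{\alpha_a}\alpha-\vartheta,\\
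k_2&=\varphi_t-7\varphi\frac{\beta_t}\beta+\psi_a-\frac{2\psi}a+\psi\frac{\beta_a}\beta+\vartheta,\\
k_3&=c\,\varphi_a+\frac1c\Big(\psi_t+6\psi\frac{c_t}c\Big).
\end{aligned}
$$
With $\varphi_\pm=\varphi\pm\psi/c$, the boundary term is
$$
\mathcal B=\tfrac12\big[(c-\dot Y)\varphi_+Z_+^2-(c+\dot Y)\varphi_-Z_-^2\big]_{a=Y},
$$
and a direct computation gives
$$
\tfrac12(k_1+k_2)\pm k_3=\Big(\partial_t\pm c\,\partial_a+7\frac{c_t}c\Big)\varphi_\pm . \tag{3.8}
$$

**Step 3: the weights.** Define $\varphi$ and $\psi$ by
$$
\varphi\pm\psi/\bar c=t^6(1\mp\mu)^7g_\pm(y),
$$
where $g_+$ is nonincreasing, $g_-$ is nondecreasing, and both are close to $1$. Since $\bar c=\nu a/(t\mu)$, the right side of (3.8) with Sedov coefficients equals
$$
\frac{\varphi_\pm}t\Big(-1\pm\nu y\,\frac{1\mp\mu}\mu\,\frac{g_\pm'}{g_\pm}\Big)\le-\frac{\varphi_\pm}t . \tag{3.9}
$$

*At the shock.* With Sedov coefficients and $g_\pm=1$, the form $\mathcal B$ is a positive multiple of $(1-\mu)^8Z_+^2-(1+\mu)^8Z_-^2$. It is positive definite on the line (3.6), because $2\mu^2=\sigma<1$ implies
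$$
\frac{|1-2\mu|(1+\mu)}{(1+2\mu)(1-\mu)}=\frac{|1-\sigma-\mu|}{1-\sigma+\mu}<1 .
$$
By continuity and (3.5), if $g_\pm$ are close enough to $1$ and $\delta_0$ is small, then
$$
\mathcal B\ge C^{-1}\big(P(Y)^2+U(Y)^2\big)-C\mathcal R^2. \tag{3.10}
$$

*Near the centre.* On $y\le y_0$ take
$$
g_\pm=\frac{1\mp\Gamma\mu}{(1\mp\mu)^7},\qquad \Gamma>7.
$$
For fixed $\Gamma$ and small $y_0$, these functions have the required monotonicity. They extend smoothly and monotonically to functions that are as close to $1$ as we wish.

On $y\le y_0$ we then have $\varphi=t^6$ and $\psi=-\Gamma\nu a t^5$. With $\vartheta=2\psi/a$, the exact coefficients at $t=1$ are
$$
k_1=6-7\frac{\alpha_t}\alpha-\Gamma\nu\Big(1+\frac{a\alpha_a}\alpha\Big),\quad
k_2=6-7\frac{\beta_t}\beta-\Gamma\nu\Big(1+\frac{a\beta_a}\beta\Big),\quad k_3=O(\Gamma a).
$$
By Lemma 3, $\alpha_t/\alpha$, $\beta_t/\beta$ and $p_a$ are bounded. Hence $a\alpha_a/\alpha=O(a)$ and $aX_a=3(J-\mathcal AJ)=O(a)$. By (1.4), $a\beta_a/\beta\ge-\frac12-Ca$. Choosing first $\Gamma$ large and then $y_0$ small gives $k_1,k_2\le-2$ and $|k_3|\le1$.

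*Away from the centre.* On $y\ge y_0/2$, choose $\vartheta$ so that $k_1=k_2$ for Sedov coefficients. By (3.8) and (3.9), the quadratic form in (3.7) is then negative definite. The exact coefficients differ from the Sedov ones by $O_{y_0}(\mathcal N)$, so this persists for small $\delta_0$.

On $[y_0/2,y_0]$ both choices of $\vartheta$ work. We pass from one to the other by a smooth convex combination, which is allowed because the form is affine in $\vartheta$.

**Step 4: conclusion.** By (3.7), (3.10) and Young's inequality,
$$
\frac{d\mathcal Q}{d\tau}\le-C^{-1}\mathcal H^2+C\mathcal R^2,\qquad
C^{-1}\mathcal H^2-C\mathcal R^2\le\mathcal Q\le C(\mathcal H^2+\mathcal R^2).
$$
For the lower bound on $\mathcal Q$ we used that $\varphi_\pm\ge C^{-1}$, which follows from $|c^{-1}-\bar c^{-1}|\le C\mathcal N^{1/2}$.

Write $[f]=\sup_{\tau_0\le\tau'\le\tau}e^{-c_0(\tau-\tau')}f(\tau')$, with $c_0$ small. Grönwall's inequality gives
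$$
[\mathcal H]\le Ce^{-c_0(\tau-\tau_0)}\mathcal N(\tau_0)+C[\mathcal R].
$$
Together with (3.4), this yields
$$
[\mathcal N]\le Ce^{-c_0(\tau-\tau_0)}\mathcal N(\tau_0)+C[\mathcal L]+C\Pi(\tau).
$$
Now (2.10) gives (3.1). Direct differentiation and (3.3) give $\frac d{d\tau}\mathcal L_0^2\le C(\mathcal N+\Pi)^2$. With (3.1) and Grönwall's inequality, this proves (3.2). ∎

## 4. A Liouville theorem for the linearized flow

In §5 we show that the linearization at fixed energy takes the form
$$
\begin{gathered}
-W_s=F\big[2z(D+h)f+\kappa\big],\qquad DW=-\frac F{1-\chi}\Big(\frac2b f_s+\kappa\Big),\\
\kappa=2(f_0'+hf_0)(\tau-s),\qquad f_0=f|_{s=0},\qquad W|_{s=0}=0,
\end{gathered} \tag{4.1}
$$
where $b=2\sigma(1-\chi)$. Here $f$ measures how early a particle reaches a given radius, $W$ is the corresponding change in the enclosed energy, and $\kappa$ is the entropy perturbation.

Define $x\ge0$ by $ds=(1-\mu^2)dx$, with $x=0$ at the shock, and put $\theta=x-s$. For profile functions, a prime denotes $d/dx$. By (2.4),
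$$
\chi'=-\chi(1-\chi)\Lambda,\qquad \theta'=\mu^2,\qquad \Lambda'=h\mu^2\Lambda,\qquad e^{h\theta}=\frac{\Lambda}{1-7\sigma/6}. \tag{4.2}
$$
So $\theta$ increases to a finite limit $\theta_\infty$.

**Proposition 5.** *Let $(f,W)$ be a bounded $C^1$ solution of (4.1) on $\{\tau\le0,\ s\ge0\}$. Suppose that $W\to0$ as $s\to\infty$, uniformly in $\tau$. Then $\kappa=0$, and $f=0$ for $\tau\le-\theta_\infty$.*

*Proof.* After mollifying in $\tau$ over past times, we may assume that all $\tau$-derivatives of $(f,W)$ satisfy the same hypotheses. After dividing $W$ and $F$ by a constant, we may assume $F(0)=\frac12$.

**Step 1: removing the derivative from the source.** Let
$$
\eta(\tau)=f_0(\tau)+(h-\sigma)\int_0^\infty e^{-\sigma\tau'}f_0(\tau-\tau')\,d\tau',
$$
so that $\eta'+\sigma\eta=f_0'+hf_0$. Put $\eta^*=\eta(\tau-s)$. Then $D\eta^*=0$ and $\kappa=2(\sigma\eta^*-\eta^*_s)$.

Substitute $W=\tilde W+2F\eta^*$ and $f=\tilde f+b\eta^*$. The terms containing $\eta_s^*$ cancel. The first equation of (4.1), and the sum of the two equations, become
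$$
\begin{aligned}
-\tilde W_s&=2zF\big[(\partial_\tau+h)\tilde f+\tilde f_s+b_1\eta^*\big],\\
\tilde W_\tau&=2zF\big[(\partial_\tau+h)\tilde f-(\mu^{-2}-1)\tilde f_s+b_3\eta^*\big],
\end{aligned} \tag{4.3}
$$
where
$$
b_1=b_s+hb+\frac{\sigma+F_s/F}z,\qquad b_3=b_s+hb-\sigma-\frac{b_s}{b\chi}.
$$
By (2.3) and (2.4),
$$
b_s=-\mu^2\zeta,\qquad (1-\mu^2)\zeta+hb=2\sigma-1,\qquad \frac{\sigma+F_s/F}{z}=n(\zeta-\sigma).
$$
Hence $b_3=-(1-\sigma)$ and $b_1=V(\sigma+\sigma\chi-1-\zeta)$. It follows that
$$
b_2:=(1-\mu^2)b_1=2(1-\sigma)\,n\,\Big[\frac13+\chi(1-\sigma-\sigma\chi)\Big]. \tag{4.4}
$$

**Step 2: reduction to a damped wave equation.** Use the coordinates $(\tilde\tau,x)$ with $\tilde\tau=\tau+\theta(x)\le0$, and write $\partial=\partial_{\tilde\tau}$. Then $\eta^*=\eta(\tilde\tau-x)$. Put
$$
\mathsf f=e^{-h\theta}\tilde f,\qquad A=2zFe^{h\theta},\qquad S=\mu^2e^{-h\theta},
$$
so that $A(0)=1$ and $S(0)=\sigma/2$. The system (4.3) becomes
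$$
\begin{aligned}
\mathsf f_x&=-\frac{\mu^2}A\,\partial\tilde W-(1-\sigma)S\eta^*,\\
\tilde W_x&=-A\Big[(\partial+h)\mathsf f+\big(b_2e^{-h\theta}-(1-\sigma)S\big)\eta^*\Big].
\end{aligned}
$$
At $x=0$ we have $\tilde W=-\eta$ and $\mathsf f=f_0-\sigma\eta$. Now set
$$
g=\mathsf f+(\eta-f_0)(\tilde\tau)+(1-\sigma)\int_0^xS(x')\,\eta(\tilde\tau-x')\,dx' .
$$
Use $(\partial+h)(\eta-f_0)=(h-\sigma)\eta$, and integrate by parts in $x'$. This gives
$$
g_x=-\frac{\mu^2}A\,\partial\tilde W,\qquad \tilde W_x=-A\big[(\partial+h)g+\mathcal K\eta\big],\qquad (g,\tilde W)|_{x=0}=\big((1-\sigma)\eta,\,-\eta\big), \tag{4.5}
$$
where, with $b_0=\frac56-\frac\sigma2-\frac{\sigma^2}2$,
$$
\mathcal K\eta=b_2e^{-h\theta}\eta(\tilde\tau-x)-b_0\,\eta(\tilde\tau)-(1-\sigma)\int_0^x(S'+hS)(x')\,\eta(\tilde\tau-x')\,dx'.
$$
Thus $\mathcal K\eta=\int\eta(\tilde\tau-x')\,dk_x(x')$ for a signed measure $k_x$ on $[0,x]$.

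**Step 3: the profile inequality.** We bound the three parts of $k_x$.

First, for $0<\sigma<6/7$,
$$
0<b_0\le b_0+\frac{\sigma^3}6=(1-\sigma)\Big(\frac56+\frac\sigma3-\frac{\sigma^2}6\Big).
$$

Second, the bracket in (4.4) is at least $\frac13-\chi^2>0$. Using $n\le\sigma$ and $1-\sigma-\sigma\chi\le(1-\sigma)(1-\sigma\chi)$, we get
$$
0\le b_2\le2(1-\sigma)\Big(\frac\sigma3+\frac{\sigma(1-\sigma)}4\Big)=(1-\sigma)\Big(\frac{7\sigma}6-\frac{\sigma^2}2\Big).
$$

Third, $-S'/S=(1-2\chi)\Lambda+h\mu^2$ lies in $[0,2h]$. So by (4.2),
$$
\int_0^\infty|S'+hS|\,dx\le h\int_0^\infty S\,dx=1-e^{-h\theta_\infty}=\frac{5\sigma}{6-2\sigma}\le\frac{7\sigma}6 .
$$

Adding the three bounds and using $\sigma(1-\sigma)\le\frac14$, the total variation of $k_x$ is at most
$$
(1-\sigma)\Big(\frac56+\frac{8\sigma}3-\frac{2\sigma^2}3\Big)\le(1-\sigma)(1+2\sigma)=:\bar k .
$$

Next, (2.3) and (2.4) give
$$
-\frac{A'}A=\frac{\Lambda+\sigma(1-\mu^2)}{1-\sigma\chi}-h\mu^2=1+n\Big(\frac23-2\sigma\chi\Big)-h\mu^2\ge1-\frac{4\sigma}{21}-\frac{5\sigma}{12}\ge1-\frac{5\sigma}8 . \tag{4.6}
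$$
We claim that
$$
\bar k^2\int_0^\infty A\,dx<4h(1-\sigma). \tag{4.7}
$$
By (4.6), it suffices to show $(1-\sigma)(1+2\sigma)^2<\frac{10}3(1-\frac{5\sigma}8)$. This is the inequality $4\sigma^3+\frac73>\frac{61}{12}\sigma$. It holds because, by AM–GM,
$$
4\sigma^3+\tfrac76+\tfrac76\ge147^{1/3}\sigma>\tfrac{61}{12}\sigma .
$$

**Step 4: a Lyapunov functional.** Since $\tilde W\to0$ as $x\to\infty$,
$$
\tilde W=\int_x^\infty A\big[(\partial+h)g+\mathcal K\eta\big]dx'. \tag{4.8}
$$
By (4.6), $|\tilde W|+|\partial\tilde W|\le CA$, where $C$ may now depend on the solution. Therefore
$$
H_0=\frac12\int_0^\infty\Big(Ag^2+\frac{\mu^2}A\tilde W^2\Big)dx
$$
is bounded. Integrating $(g\tilde W)_x$ and using (4.5) gives
$$
\partial H_0+h\int_0^\infty Ag^2dx+(1-\sigma)\eta^2=-\int_0^\infty Ag\,\mathcal K\eta\,dx .
$$

Choose $h_1<h$ such that (4.7) still holds with $h_1$ in place of $h$. By Cauchy–Schwarz,
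$$
|g\,\mathcal K\eta|\le h_1g^2+\frac{\bar k}{4h_1}\int\eta(\tilde\tau-x')^2\,d|k_x|(x').
$$
Add a bounded memory term:
$$
H=H_0+\frac{\bar k}{4h_1}\int_0^\infty A(x)\int\Big(\int_{\tilde\tau-x'}^{\tilde\tau}\eta^2\Big)d|k_x|(x')\,dx .
$$
Then $H\ge0$, and for some $c_1>0$,
$$
\partial H\le-c_1\Big(\int_0^\infty Ag^2dx+\eta^2\Big).
$$

Since $H$ is bounded, $\int Ag^2dx+\eta^2$ is integrable on $(-\infty,0]$. It is also Lipschitz, so it tends to $0$ as $\tilde\tau\to-\infty$. The same argument applies to the $\tau$-derivative of the solution, so $\int A(\partial g)^2dx\to0$. By (4.8) and dominated convergence, $H\to0$ as $\tilde\tau\to-\infty$.

Since $H$ is nonnegative and nonincreasing, it vanishes identically. Thus $g=0$ and $\eta=0$. Then $f_0'+hf_0=0$, and boundedness forces $f_0=0$. Hence $\kappa=0$, and $f=0$ wherever $\tilde\tau\le0$. ∎

## 5. Proof of Theorem 1

**Proposition 6.** *There are $L\ge1$ and $\delta\in(0,\delta_0]$ with the following property. If a smooth shock solution with $E=\bar E$ satisfies (1.4) and $\mathcal N+\Pi\le\delta$ on $[\tau-L,\tau]$, then*
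$$
\mathcal N(\tau)\le\tfrac12\sup_{[\tau-L,\tau]}\mathcal N+L\,\Pi(\tau).
$$

*Proof.* Suppose not. After scaling, there are solutions on $-i\le\tau\le0$, for $i\to\infty$, such that
$$
\varepsilon_i:=\sup_{[-i,0]}\mathcal N_i\to0,\qquad \mathcal N_i(0)>\frac{\varepsilon_i}2,\qquad p_{\infty,i}\le\frac{\varepsilon_i}i .
$$

**Step 1: compactness.** Fix a compact time interval and $a_0>0$. By Lemma 3, the functions $q_0,q_1,q_2,v_2$, divided by $\varepsilon_i$, are bounded in $H^1(a_0,Y_i)$. Their time derivatives are bounded in $L^2(a_0,Y_i)$. They are therefore equicontinuous up to the shock. Near the centre, the first two are bounded and the last two are $O(a^{-1/2})$.

Also, $(\omega_i-\bar\omega)/\varepsilon_i$ is bounded and is equi-Lipschitz away from $a=0$. By (3.3), $(Y_i-\bar Y)/\varepsilon_i$ is locally equi-Lipschitz.

Along a subsequence, all these functions converge locally uniformly for $a>0$ and $\tau\le0$. Their shock traces converge as well. By (2.5) and dominated convergence, the same is true of $(Z_i-\bar Z)/\varepsilon_i$ for
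$$
Z=r,\ u,\ \rho,\ p,\ \omega,\qquad m=\int_0^a\omega\,a'^2da',\qquad \mathcal E=\int_0^a\Big(\frac{\omega u^2}2+\frac{pJ}{\gamma-1}\Big)a'^2da' .
$$
Call the limits $\check Z$. By (1.2), $(R_i-\bar R)/\varepsilon_i$ converges in $C^1_{\rm loc}$ to a function $\hat R$.

By (2.9), $|\check Z|\le C\bar Z$ for $Z=r,u,p$, uniformly in $\tau\le0$. In the limit, every particle has crossed the shock at some finite $\tau$. The bound on $\mathcal S$ at that time gives $|\check\omega|\le C\bar\omega$. Consequently $|\check m|\le C\bar m$ and $|\check{\mathcal E}|\le C\bar{\mathcal E}$.

**Step 2: the limit equations.** We again omit bars. At fixed mass, the difference quotients converge to $\hat Z=\check Z-\check m\,Z_m$. Since $K=\omega^{-\gamma}$,
$$
\kappa:=\frac{\hat K}K=\frac{\check m}m-\gamma\frac{d\check m}{dm}. \tag{5.1}
$$
We may pass to the limit in (2.1). So $\hat r$ and $\hat{\mathcal E}$ are $C^1$, and the linearization of (2.1) holds. Define
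$$
T=\frac{\hat r}u,\qquad f=\frac T{ht},\qquad W=\hat{\mathcal E}+pr^2\hat r .
$$
By Step 1 and §2.2, $f=3\hat r/(Vr)$ is bounded and $|W|\le CF$.

The linearized relations give
$$
\hat e+p\,(r^2\hat r)_m=e\kappa,\qquad \frac{\hat p}p=\kappa-\gamma\rho\,(r^2\hat r)_m .
$$
The blast wave satisfies $r^2p_m=-u_t$ and $p_t=-\gamma p\rho\,(r^2u)_m$. Hence
$$
\begin{aligned}
W_m&=u\hat r_t-u_t\hat r+e\kappa=u^2T_t+e\kappa,\\
W_t&=-r^2u(\hat p-p_tT)=r^2up\,(\gamma\rho r^2u\,T_m-\kappa).
\end{aligned}
$$
By (2.2), $T_t=(D+h)f$ and $\gamma V/n=2/b$, these are the two differential equations in (4.1).

**Step 3: the boundary conditions.** The mass defect $m_i(Y_i)-R_i^3/3$ is conserved. Evaluating it at $\tau=-i$ shows that it is $O(\varepsilon_ie^{-i})$. So the variation of the shocked mass is $R^2\hat R$. At the Sedov shock,
$$
1-\frac1\rho=\frac u{\dot R},\qquad e=\frac{u^2}2,\qquad p=u\dot R .
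$$
We linearize three identities that hold at the shock.

* From $r_i=R_i$ we get $\hat r+\hat R/\rho=\hat R$. Thus $T=\hat R/\dot R$.
* From $E_i=\bar E$ we get $\mathcal E_i=\bar E+o(\varepsilon_i)$. Thus $\hat{\mathcal E}=-u^2R^2\hat R$, and so $W=0$.
* From $K_i=\text{const}\cdot\dot R_i^2+o(\varepsilon_i)$ we get $\kappa+2T\ddot R/\dot R=2\dot R^{-1}\frac{d}{dt}\hat R$. Thus $\kappa=2\,dT/dt$ along the shock.

Since $\kappa$ depends only on $m$, the last identity gives $\kappa=2(f_0'+hf_0)(\tau-s)$. This completes (4.1).

**Step 4: contradiction.** By Proposition 5, $\kappa=0$, and $\hat r=0$ for $\tau\le-\theta_\infty$. Hence also $\hat u=\hat p=\hat R=0$ there. By (5.1), $\check m$ is a multiple of $m^{1/\gamma}$. The bound $|\check m|\le Cm$ then forces $\check m=0$.

So $\check r,\check u,\check p$ vanish for $\tau\le-\theta_\infty$. So does the limit $\check Y$ of $(Y_i-\bar Y)/\varepsilon_i$, because $\hat R=\check r+r_a\check Y$ at the shock. The limits of $q_1/\varepsilon_i$, $q_2/\varepsilon_i$ and $v_2/\varepsilon_i$ are time derivatives of vanishing limits, so they vanish too.

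Therefore $\mathcal L_{0,i}/\varepsilon_i\to0$ locally uniformly on $(-\infty,-\theta_\infty]$. Apply (3.1), and let first $i\to\infty$ and then $\tau_0\to-\infty$. This gives $\mathcal N_i(-\theta_\infty)/\varepsilon_i\to0$. By (3.2), $\mathcal N_i(0)/\varepsilon_i\to0$, a contradiction. ∎

*Proof of Theorem 1.* Define $\lambda_0$ by $e^{\lambda_0L}=3/2$, and put
$$
B(\tau)=C_1\big(\mathcal N(0)e^{-\lambda_0\tau}+\Pi(\tau)\big).
$$
Here $\mathcal N(0)>0$, since $\omega(0)>0=\bar\omega(0)$. Take $C_1\ge8L$ so large that (3.2) gives $\mathcal N\le B/2$ for $\tau\le L$. Then take $\varepsilon$ with $(2C_1+1)\varepsilon\le\delta$.

Suppose that $\mathcal N\le B$ and $\Pi\le\varepsilon$ on $[0,\tau]$. If $\tau\le L$, then $\mathcal N(\tau)\le B(\tau)/2$. If $\tau\ge L$, Proposition 6 gives
$$
\mathcal N(\tau)\le\tfrac12\cdot\tfrac32B(\tau)+L\Pi(\tau)\le\tfrac78B(\tau).
$$
By continuity, $\mathcal N\le B$ for as long as the solution exists and $\Pi\le\varepsilon$. This is (1.5) with $\lambda=6\lambda_0/5$. The bound on (1.6) follows from (2.9).

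It remains to continue the solution. On a bounded time interval, Lemma 3 bounds $p$, $1/p$, $p_a$, $r_a=JX^{-2/3}$ and $1/r_a$. It also bounds
$$
\frac ur=\frac{X_t}{3X},\qquad u_r=\frac{J_t}J-\frac{2u}r .
$$
On $[0,Y(1)]$, $\omega$ is a fixed smooth positive function. Beyond $Y(1)$, it is controlled in $C^1$ and bounded below by (3.3). Finally, $p-p_\infty$ is bounded below at the shock. By (LT), the solution cannot break down while $\Pi\le\varepsilon$. ∎

## 6. Admissible data

*Proof of Proposition 2.* We first replace the singular core of the blast wave by a smooth one. Let $\iota$ be smooth and nondecreasing, equal to a positive constant near $0$, with $\iota(a)=a$ for $a\ge1$. Define $\omega^i,p_3^i,p_4^i$ by evaluating $\bar\omega,\partial_t^3\bar p,\partial_t^4\bar p$ at $t=1$ and at the label $\iota(ia)/i$. These functions converge uniformly to their Sedov values, and $a(\omega^i-\bar\omega)'\to0$ uniformly.

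For $j\le2$, let $G_j[p_0,\dots,p_4]$ be the expression for $\partial_t^jG$ given by (2.5), with each $\partial_t^kp$ replaced by $p_k$. It is $a$ times a smooth function of $\mathcal A$-averages of smooth functions of the $p_k$. On a small interval $[0,a_*]$ independent of $i$, the contraction principle in $C[0,a_*]$ solves
$$
p_j(a)=\partial_t^j\bar p(0,1)-\int_0^a\omega^i\,G_j[p_0,p_1,p_2,p_3^i,p_4^i]\,da',\qquad j=0,1,2 .
$$
The solutions converge uniformly to $\partial_t^j\bar p$. In the variable $a^2$, the operator $\mathcal A$ preserves $C^k$ and the integral gains one derivative. So the solutions are smooth functions of $a^2$, and they converge in $C^\infty$ away from $a=0$.

Take the data
$$
\omega=\omega^i,\qquad p=p_0,\qquad w=-\frac a3\,\mathcal A(\alpha p_1).
$$
They are smooth near the origin of $\mathbb R^3$ and have positive density. Since $\omega^i>0$ and $\mathcal A$ is injective, (2.5) shows successively that $\partial_t^jp=p_j$ for $j\le4$.

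Glue these data to the blast wave by a cutoff on a fixed annulus. The resulting data are unchanged near the shock, so they are admissible for $p_\infty=0$. They satisfy $\omega'\ge0$ for large $i$, and $\mathcal N(0)\to0$.

For small $p_\infty>0$, prescribe the values (1.2) on the noncharacteristic curve $r=\bar R(t)$. The Cauchy–Kovalevskaya theorem gives a solution near $(r,t)=(1,1)$ that depends analytically on $p_\infty$. Glue in its trace at $t=1$ just behind the shock. This gives compatibility of all orders, and changes $\mathcal N(0)$ by a quantity that tends to $0$ with $p_\infty$.

Finally, since $\bar u>0$, adding a small bump to $u$ on an interior annulus restores $E=\bar E$. ∎

**Corollary 7 (vacuum at the centre).** *Let $p_\infty=0$. Consider data that coincide with the blast wave near $r=0$, are smooth with $\rho,p>0$ for $0<r\le R$, and are compatible at the shock. Assume that $E=\bar E$, that $\mathcal N(0)<\varepsilon$, and that (1.4) is strict for $a>0$. Then there is a global weak solution with a single shock. It is locally Lipschitz on $0<r\le R(t)$, and the quantity (1.6) is at most $C\mathcal N(0)t^{-\lambda}$.*

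*Proof.* Replace the core as above, inside the region where the data equal the blast wave, and restore the energy. The approximate data satisfy the hypotheses of Theorem 1, and $\mathcal N_i(0)\to\mathcal N(0)$. On bounded time intervals, the solutions are uniformly bounded, they are equi-Lipschitz away from the centre, and their shock paths are bounded in $C^2$. The Arzelà–Ascoli theorem and dominated convergence give the limit solution. ∎

Uniqueness is not claimed in Corollary 7. The exponent $\lambda$ in Theorem 1 comes from compactness and is not explicit.
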